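# An Event-Based Box Approach for Multi-Resource Scheduling: Speed Θ(√log D) Is Necessary and Sufficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jobs of known size arrive online and share $D$ divisible resources, and each job progresses at a rate that is a concave function of the resources it receives. We determine, up to a constant factor, the speed that an online algorithm needs in order to be competitive for weighted flow time. A deterministic event-based policy is $(1+\varepsilon)$-competitive at speed $O(\varepsilon^{-1}\sqrt{\log D})$, for any number of jobs. Geometrically, the policy keeps two hyper-rectangles of rates. One is reserved from a prediction and stays feasible under all future arrivals, and the other solves a volume maximization problem. Conversely, below speed $c\sqrt{\log D}$, for an absolute constant $c>0$, every randomized online algorithm has competitive ratio $e^{\Omega(\sqrt D)}$, even for unit weights and linear packing constraints.

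## 1. Introduction

A job in a computing cluster needs processors, memory and bandwidth at the same time [2], and a transfer in a network needs every link on its route [3]. Im, Kulkarni and Munagala [4] unified such systems as *polytope scheduling*, in which the vector of processing rates must satisfy packing constraints at every instant. A standard measure of service is the *weighted flow time*, the weighted sum of the times that jobs spend in the system.

Even on one machine, no online algorithm is constant-competitive for this objective [5, 6]. One therefore gives the algorithm a faster system than the offline optimum and asks how much speed it needs [7]. With one resource, speed $1+\varepsilon$ suffices [8]. With $D$ packing constraints, running one job at a time turns this into speed $(1+\varepsilon)D$.

Constant speed is known to suffice in several structured cases, and the question of which systems admit it has remained open [4, 9, 10]. For general systems and jobs of known size, we know of no published result that excludes constant speed, and of no upper bound in terms of $D$ alone that is sublinear in $D$.

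Our design resembles one from event-based control. Sharifi Kolarijani, Bregman, Mohajerin Esfahani and Keviczky [1] use the prediction of a model predictive controller to construct hyper-rectangles within which feasibility is guaranteed. Each coordinate watches its own trigger, the rectangles are sized by maximizing a log-volume over their vertices, and nothing is recomputed between events. They do not consider scheduling.

**Statement of contribution:** We settle the question of how much speed $D$ resources require. On release, a job predicts the congestion caused by earlier jobs and reserves a rate for later use. A local clock triggers the reservation. Until the job finishes, it also takes part in a volume maximization that runs on separate capacity. The results are as follows.

- **Recursive feasibility:** The reserved rates always form a hyper-rectangle inside the feasible region of speed $O(\sqrt{\log D})$, whatever arrives later (Theorem 4.2).
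- **Near-optimal cost:** At speed $O(\varepsilon^{-1}\sqrt{\log D})$ the policy is $(1+\varepsilon)$-competitive, for arbitrary weights and concave utilities (Theorem 4.3).
- **Matching lower bound:** At speed $\sigma$, every randomized algorithm has ratio at least $\exp(De^{-O(\sigma^2)})/O(\sigma^2)-1$ (Theorem 4.4). The threshold speed is therefore $\Theta(\sqrt{\log D})$ (Corollary 4.5).

**Literature review:** We first describe the known guarantees, and then the techniques on which we build.

*Related works:* The closest work is [4]. For general polytopes with $n$ jobs, it shows that Proportional Fairness is $O(\log n)$-speed $O(\log n)$-competitive. It also shows that deterministic algorithms that do not know job sizes need speed $\Omega(\sqrt{\log n})$, and that speed $e+\varepsilon$ suffices under a monotonicity condition. The lower bound there says nothing about algorithms that know the sizes.

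Speed $1+\varepsilon$ suffices on unrelated machines [11] and, by a result of Chen, Im and Petety [9], under substitutes conditions. Dinitz and Moseley [12] obtain speed $2+\varepsilon$ for matching constraints. Jäger, Lindermayr and Zondervan [10] obtain speed $2+\varepsilon$ for support-submodular polytopes, and $2c+\varepsilon$ for binary constraint matrices with at most $c$ ones per column. Our upper bound needs no structure beyond concavity.

*Algorithmic viewpoint:* Several ingredients have earlier origins.

- Prices that grow exponentially with load come from online routing [13]. Comparing them with an offline schedule is a form of dual fitting [11].
- Spreading a job evenly over a window is the average-rate rule of [14].
- Favoring recent arrivals is due to [15], and shares based on powers of prefix weights appear in [16].
- Inscribed boxes are studied in [17], and the log-volume objective for rates is that of Proportional Fairness [3, 4]. Our estimate for it is a standard greedy comparison [18].
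- The lower bound reduces its number of constraints by sampling, as in [19].

Section 2 fixes notation and Section 3 states the problem. Section 4 gives the policy and the main results, which are proved in Section 5. Section 6 works out an example, and Section 7 lists open questions.

## 2. Notation and Preliminaries

**Notation:** We write $[k]=\{1,\dots,k\}$. Inequalities between vectors hold entrywise, $a\circ b$ is the entrywise product, and $\mathbf 1$ is the all-ones vector. The indicator of a statement $E$ is $\mathbb I[E]$. For $l\le u$, the hyper-rectangle with these extreme vertices is $\mathcal B(l,u)=\{x:l\le x\le u\}$.

The only cited result used in the proofs is the following.

**Lemma 2.1 (Chernoff bounds [20, Theorem 1.1]).** *Let $\bar X$ be the average of $D$ independent, identically distributed random variables with values in $[0,B]$ and mean $\mu$. Then*
$$\Pr[\bar X<\mu/2]\le e^{-D\mu/(8B)},\qquad \Pr[\bar X>2\mu]\le e^{-D\mu/(3B)}.$$

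## 3. Multi-Resource Scheduling Model

There are $D$ resources of unit capacity. Job $j\in[n]$ has a release time $r_j$, a weight $w_j>0$, and a set $\mathcal K_j\subset\mathbb R_{\ge0}\times[0,1]^D$. A pair $(y,f)\in\mathcal K_j$ means that, with resource shares $f$, the job can be completed at the rate of a fraction $y$ per unit time. Jobs are indexed in order of release, with ties broken arbitrarily.

**Assumption 3.1 (Job sets).** Each $\mathcal K_j$ is compact and convex and contains the origin. The maximal rate $\rho_j:=\max\{y:(y,f)\in\mathcal K_j\}$ is positive.

**Definition 3.2 (Schedules and competitiveness).** A *schedule of speed $\sigma$* consists of measurable functions with
$$(y_j(t),f_j(t))\in\sigma\mathcal K_j,\qquad \sum_j f_j(t)\le\sigma\mathbf 1.$$
Job $j$ completes at the first time $C_j$ at which $\int_{r_j}^{C_j}y_j\,dt=1$, and $(y_j,f_j)$ vanishes outside $[r_j,C_j)$. The flow time is $F_j=C_j-r_j$, and the cost is $J=\sum_jw_jF_j$.

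An online algorithm knows $D$ and learns $(w_j,\mathcal K_j)$ at time $r_j$. It is *$R$-competitive at speed $\sigma$* if, on every fixed instance, its expected cost at speed $\sigma$ is at most $R$ times the cost of every schedule of speed 1.

Let $A(t)$ be the set of released, unfinished jobs, and let $\mathcal P(t)\subset\mathbb R^{A(t)}_{\ge0}$ be the set of rate vectors that they can attain at speed 1. This set is compact, convex and downward closed. At speed $\sigma$ the attainable set is $\sigma\mathcal P(t)$.

**Remark 3.3 (Special cases).** A job of size $p_j$ with a continuous concave utility $u_j\ge0$ corresponds to $\mathcal K_j=\{(y,f):0\le y\le u_j(f)/p_j\}$. Polytope scheduling with $D$ constraints is the *linear case*: job $j$ has a nonzero column $b_j\in\mathbb R^D_{\ge0}$, and working on it at rate $q$ consumes $qb_j$. Routing in a network with $D$ links, with free choice of paths, is obtained by letting $\mathcal K_j$ describe the feasible flows between the terminals of job $j$.

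**Problem 3.4.** As a function of $D$, determine the speed at which a constant-competitive online algorithm exists.

## 4. Main Results

Fix $\varepsilon\in(0,1]$ and set
$$\gamma=\sqrt{\ln(3D)},\qquad \Lambda=200\gamma,\qquad s=\Lambda/\varepsilon,\qquad m=\ln(2e\Lambda D/\varepsilon).\tag{1}$$
Note that $\gamma\ge1$ and $m\ge\gamma^2$.

### 4.1. Construction of the Reserved Hyper-Rectangle

At its release, job $j$ is assigned a *horizon* $h_j>0$, a *demand* $a_j\in\mathbb R^D_{\ge0}$ and a *price* $v_j\in\mathbb R^D_{\ge0}$. We first describe the clocks and then the assignment.

Job $j$ has a clock $\tau_j$, started at $\tau_j(r_j)=0$. Its reservation is *open* from $r_j$ until $\tau_j$ reaches $2h_j$, even if the job has already finished. Let $W(t)$ be the total weight of the open jobs, and let $W_j(t)$ be the total weight of the open jobs $i\le j$. The clock of an open job obeys
$$\dot\tau_j(t)=c_j(t):=\big(W_j(t)/W(t)\big)^{1/m}\in(0,1].\tag{2}$$
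Thus an old clock slows down only when its job is far outweighed by later jobs.

At time $r_j$, simulate (2) as if no job after $j$ will arrive and $j$ will never close. Let $S_j(u)$ be the set of jobs $i<j$ that are open in this prediction when $\tau_j=u$. This set shrinks as $u$ grows and is eventually empty. Define the *quote*
$$Q_j(u)=\sum_{i\in S_j(u)}\Big(\frac{w_i}{\Lambda D}\mathbf 1+\mathbb I[C_i>r_j]\,v_i\Big).\tag{3}$$
All terms are known at time $r_j$.

For $h\ge\Lambda/\rho_j$, let
$$\mathcal A_j(h)=\{a:(\Lambda/h)(1,a)\in\mathcal K_j\}.$$
These are the total consumptions with which job $j$, running alone at speed 1, can finish in time $h/\Lambda$. The set is nonempty and compact, and its elements satisfy $\|a\|_\infty\le h/\Lambda$.

The horizon $h_j$ is the smallest $h\in\{2^k\Lambda/\rho_j:k=0,1,\dots\}$ such that
$$2\gamma\min_{a\in\mathcal A_j(h)}\langle a,Q_j(h)\rangle\le w_jh.\tag{4}$$
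It exists because $Q_j(h)=0$ for large $h$. The demand $a_j$ is a minimizer in (4) for $h=h_j$, and the price is
$$v_j=\frac{2\gamma}{h_j}\,a_j\circ Q_j(h_j).\tag{5}$$
By (4), $\|v_j\|_1\le w_j$.

**Definition 4.1 (Triggering mechanism).** Job $j$ is *triggered* while it is unfinished and $h_j\le\tau_j(t)<2h_j$. Its reserved rate is $z_j(t)=c_j(t)/h_j$ while it is triggered, and zero otherwise. The corresponding consumption is $z_j(t)a_j$.

### 4.2. Event-Based Implementation

The second hyper-rectangle has a fixed lower vertex $-\underline x$, where $\underline x_j=s\rho_j$. Its upper vertex $x(t)$ maximizes the weighted log-volume of $\mathcal B(-\underline x,x)$:
$$\max_{x\in s\mathcal P(t)}\ \sum_{j\in A(t)}w_jh_j\,\underline x_j\,\ln(x_j+\underline x_j).\tag{6}$$
This is the vertex form of volume maximization in [1, Theorem 4.4], with weights added and one vertex frozen.

The policy runs the jobs at rates
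$$y(t)=z(t)+x(t).\tag{7}$$
The rates change only when a job is released, is triggered, completes, or closes.

**Theorem 4.2 (Recursive feasibility).** *For every input and at every time,*
$$\mathcal B(0,z(t))\subseteq(2m/\gamma)\,\mathcal P(t).$$
*Every job completes no later than the time at which its reservation closes.*

**Theorem 4.3 (Competitive ratio).** *Under Assumption 3.1, the policy (7) is $(1+48\varepsilon)$-competitive at speed $220\,\varepsilon^{-1}\sqrt{\ln(3D)}$.*

**Theorem 4.4 (Lower bound).** *Let $\sigma\ge1$ and $K=\lceil131\sigma\rceil$. On $D$ resources, every randomized online algorithm of speed $\sigma$ has competitive ratio at least*
$$\frac{\exp(D/4^{K^2})}{8K^2}-1.$$
*This holds already in the linear case with unit weights.*

If $1\le\sigma\le\sqrt{\ln D}/220$, then $K\le132\sigma$, so $4^{K^2}\le\sqrt D$ and $8K^2\le3\ln D$. This gives the answer to Problem 3.4.

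**Corollary 4.5 (Threshold speed).** *Speed $O(\sqrt{\log D})$ suffices for competitive ratio 2. At any speed $1\le\sigma\le\sqrt{\ln D}/220$, every randomized algorithm has ratio at least $e^{\sqrt D}/(3\ln D)-1$.*

### 4.3. Further Comments on Complexity and Speed

**Remark 4.6 (Number of events).** There are at most $4n$ events. Each requires one solution of the convex program (6), and a release also requires the search (4). The policy does not need to know $n$ or any bound on weights and sizes.

**Remark 4.7 (Origin of the square root).** Prices grow exponentially in the reserved load, at a rate of order $\gamma$, so reservations need speed about $(\log D)/\gamma$. Such steep prices inflate the horizons by a factor of order $\gamma$. This is affordable because the program (6) finishes all but an $O(1/s)$ share of the jobs, weighted by $w_jh_j$, no later than the optimum does. Taking $s$ of order $\gamma$ gives total speed of order $\gamma+(\log D)/\gamma$.

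## 5. Technical Proofs

### 5.1. Proof of Theorem 4.2

**1) Exactness of the prediction:** If $i<j$ are both open, then (2) gives
$$\frac{d\tau_i}{d\tau_j}=\Big(\frac{W_i}{W_j}\Big)^{1/m}.$$
The right side depends only on which of the jobs $1,\dots,j$ are open. Hence the older clocks, as functions of $\tau_j$, are unaffected by later arrivals and by completions. Consequently, whenever $\tau_j(t)=u<2h_j$, the set of open jobs $i<j$ is exactly $S_j(u)$.

**2) Load of one reservation:** Fix a time $t$ and a resource $d$. For open jobs put
$$g_i=\frac{w_i}{\Lambda D}+\mathbb I[C_i>t]\,v_{i,d},\qquad P_j=\sum_{i\le j,\ i\text{ open}}g_i.$$
Let $j$ be triggered. By Step 1, the older open jobs lie in $S_j(h_j)$. Those that are unfinished at $t$ were also unfinished at $r_j$. Therefore $P_j\le Q_{j,d}(h_j)+g_j$.

We also have $\gamma a_{j,d}/h_j\le\gamma/\Lambda\le1/2$. Together with (5), this gives
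$$\frac{\gamma a_{j,d}}{h_j}P_j\le\frac{v_{j,d}}2+\frac{g_j}2\le g_j.$$
It follows that
$$z_ja_{j,d}\le\frac{c_j\,g_j}{\gamma P_j}.\tag{8}$$
For open jobs that are not triggered, (8) is trivial.

**3) Total load:** Renumber the open jobs $1,\dots,k$ in order of release, and put $c_0=0$, so that $c_0<c_1<\dots<c_k=1$. Since $v_{i,d}\le w_i$, we have $P_k\le2W$. Also $P_i\ge W_i/(\Lambda D)=c_i^mW/(\Lambda D)$.

For $j>i$ we have $g_j/P_j\le\ln(P_j/P_{j-1})$, and $g_i/P_i\le1$. Hence
$$\sum_{j\ge i}\frac{g_j}{P_j}\le1+\ln\frac{P_k}{P_i}\le1+\ln(2\Lambda D)+m\ln\frac1{c_i}\le m+m\ln\frac1{c_i}.$$
Summation by parts yields
$$\sum_jc_j\frac{g_j}{P_j}=\sum_i(c_i-c_{i-1})\sum_{j\ge i}\frac{g_j}{P_j}\le m+m\int_0^1\ln\frac1c\,dc=2m.$$
By (8), $\sum_jz_ja_j\le(2m/\gamma)\mathbf 1$.

Since $a_j\in\mathcal A_j(h_j)$, we also have $z_j(1,a_j)\in\Lambda^{-1}\mathcal K_j\subseteq(2m/\gamma)\mathcal K_j$. Thus $z(t)\in(2m/\gamma)\mathcal P(t)$, and the inclusion follows by downward closure.

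**4) Completion:** Clock rates are bounded below on a given instance, so every reservation closes in finite time. While $\tau_j$ runs from $h_j$ to $2h_j$, the rate $c_j/h_j$ integrates to 1. The job has therefore finished by the closing time. ∎

### 5.2. Proof of Theorem 4.3

By Theorem 4.2 and convexity, (7) is feasible at speed $s+2m/\gamma$. From (1),
$$m\le6+\ln\gamma+\gamma^2+\ln(1/\varepsilon)\le9\gamma^2/\varepsilon,$$
so this speed is at most $218\gamma/\varepsilon$.

Fix a schedule $(y_j^*,f_j^*)$ of speed 1, with completion times $C_j^*$, flow times $F_j^*$ and finite cost $J^*$. Let $T_j$ be the real time for which $j$ is open, and put
$$H=\sum_jw_jh_j,\qquad V=\sum_jw_jT_j=\int W(t)\,dt.$$
Both are finite. The proof has five steps.

**1) Clocks are rarely slow:** Let $U_j$ be the time during which $j$ is open and $c_j<1/e$. The clock advances by $2h_j$ in total, so
$$T_j\le2e\,h_j+U_j.\tag{9}$$
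At any time, the open jobs with $c_j<1/e$ are those with $W_j<e^{-m}W$. They form an initial segment of the open jobs, of total weight less than $e^{-m}W$. Thus $\sum_jw_jU_j\le e^{-m}V$.

Summing (9) gives $V\le2eH+e^{-m}V$. Since $e^{-m}\le\varepsilon/(2e\Lambda)\le1/1000$, we obtain
$$V\le6H,\qquad\sum_jw_jU_j\le\frac{3\varepsilon}{e}\cdot\frac H\Lambda.\tag{10}$$

**2) Few jobs are late:** Call $j$ *late* if $C_j>C_j^*$. Every feasible point of (6) satisfies $0\le x_j\le\underline x_j$. The $j$-th partial derivative of the objective therefore lies in $[w_jh_j/2,\ w_jh_j]$.

The restriction of $s\,y^*(t)$ to $A(t)$ is feasible for (6). First-order optimality of $x(t)$ thus gives
$$\frac s2\sum_{j\in A(t)}w_jh_j\,y_j^*(t)\le\sum_{j\in A(t)}w_jh_j\,x_j(t).$$
Integrate over time. On the right, $\int x_j\,dt\le1$. On the left, a late job belongs to $A(t)$ throughout $[r_j,C_j^*]$, so it contributes $\int y_j^*\,dt=1$. Hence
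$$\sum_{j\text{ late}}w_jh_j\le\frac{2H}s=2\varepsilon\frac H\Lambda.\tag{11}$$

**3) Cost in terms of horizons:** A job that is not late has $F_j\le F_j^*$. A late job has $F_j\le T_j$ by Theorem 4.2. By (9)–(11),
$$J\le J^*+\Big(4e+\frac3e\Big)\varepsilon\frac H\Lambda\le J^*+12\varepsilon\frac H\Lambda.\tag{12}$$

**4) Horizons in terms of cost:** Call $j$ *long* if $h_j\ge2\Lambda F_j^*$. The other jobs contribute at most $2\Lambda J^*$ to $H$.

Let $j$ be long. Since $F_j^*\ge1/\rho_j$, the value $h_j/2$ was a candidate for the horizon, and it failed (4). Put $a_j^*=\int f_j^*\,dt$. The interval $[r_j,\ r_j+h_j/(2\Lambda)]$ contains $[r_j,C_j^*]$. The average of $(y_j^*,f_j^*)$ over this interval is $(2\Lambda/h_j)(1,a_j^*)$, which lies in $\mathcal K_j$ by convexity. So $a_j^*\in\mathcal A_j(h_j/2)$, and the failure of (4) gives
$$w_jh_j<4\gamma\,\langle a_j^*,Q_j(h_j/2)\rangle.\tag{13}$$

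Define
$$\beta(t)=\frac{W(t)}{\Lambda D}\mathbf 1+\sum_i\mathbb I\big[r_i\le t\le C_i+T_i/\Lambda\big]\,v_i.$$
We claim that $Q_j(h_j/2)\le\beta(t)$ for every long $j$ and every $t\in[r_j,C_j^*]$.

Take $i\in S_j(h_j/2)$. By exactness of the prediction, $i$ is still open when $\tau_j=h_j/2$. Since $c_j\le1$, this happens no earlier than $r_j+h_j/2$. Hence $i$ is open at $t$, and $T_i\ge h_j/2$. If moreover $C_i>r_j$, then
$$t\le r_j+\frac{h_j}{2\Lambda}<C_i+\frac{T_i}\Lambda.$$
Every term of (3) therefore occurs in $\beta(t)$, which proves the claim.

Now use (13), the claim, and $\sum_jf_j^*(t)\le\mathbf 1$:
$$\sum_{j\text{ long}}w_jh_j\le4\gamma\int\Big\langle\sum_jf_j^*(t),\beta(t)\Big\rangle dt\le4\gamma\int\|\beta(t)\|_1\,dt.$$
Since $\|v_i\|_1\le w_i$, the last integral is at most
$$\frac V\Lambda+\sum_iw_i\Big(F_i+\frac{T_i}\Lambda\Big)=J+\frac{2V}\Lambda.$$
With (10), we conclude that
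$$H\le2\Lambda J^*+4\gamma\Big(J+12\frac H\Lambda\Big).\tag{14}$$

**5) Competitive ratio:** Put $X=H/\Lambda$. Divide (14) by $\Lambda=200\gamma$, and insert (12) with $\varepsilon\le1$:
$$X\le2J^*+\frac{J^*+24X}{50}.$$
Hence $X\le4J^*$, and (12) gives $J\le(1+48\varepsilon)J^*$. ∎

### 5.3. Proof of Theorem 4.4

Put
$$L=K^2,\qquad M=\big\lfloor\exp(D/4^L)/(2K)\big\rfloor,\qquad N=(2M)^L.$$
If $M=0$, the stated bound is negative. Otherwise $D\ge4^L\ln(2MK)$, and it suffices to prove a ratio of at least $M/(4K)$.

In this proof, rates are measured in units of work. Working on job $j$ at rate $q_j$ uses $q_jb_{j,d}$ of resource $d$.

**1) The instance:** For $\ell=0,\dots,L-1$, divide $[0,N)$ into consecutive half-open *windows* of length $(2M)^\ell$, said to have level $\ell$. The *ancestors* of a window are the windows of higher level that contain it.

Each half of a window of level $\ell+1$ consists of $M$ windows of level $\ell$. Similarly, each half of $[0,N)$ consists of $M$ windows of level $L-1$. For a window $I$, let $r_I$ be its left endpoint, and let $E_I$ be the right endpoint of the group of $M$ windows to which it belongs. Then
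$$E_I-r_I\le M|I|,\qquad\sum_I(E_I-r_I)=LN\,\frac{M+1}2.\tag{15}$$

At time $r_I$, release $K$ jobs $(I,1),\dots,(I,K)$, each of weight 1 and size $|I|/2$. The window also has a *secret* $\kappa_I\in[K]$.

Each resource $d$ assigns to each window $I$ a symbol $\xi_{d,I}\in\{\diamond,*\}\cup[K]$. The symbols are chosen in Step 3. They determine three factors:

| symbol $\xi$ | $\varphi_k(\xi)$ | $\psi_{I,1}(\xi)$ | $\psi_{I,2}(\xi)$ |
|---|---|---|---|
| $\diamond$ | $0$ | $1$ | $1$ |
| $*$ | $1/K$ | $1-1/K$ | $0$ |
| $k'\in[K]$ | $\mathbb I[k'=k]$ | $0$ | $\mathbb I[k'=\kappa_I]$ |

The column of job $(I,k)$ is
$$b_{(I,k),d}=\varphi_k(\xi_{d,I})\prod_{I'\text{ ancestor of }I}\psi_{I',\,\eta(I',I)}(\xi_{d,I'}),$$
where $\eta(I',I)\in\{1,2\}$ tells which half of $I'$ contains $I$. In particular, no job released before the midpoint of a window depends on the secret of that window.

**2) Offline cost:** In the first half of each window $I$, run $(I,\kappa_I)$ at rate 1. In the second half, run the other $K-1$ jobs of $I$ at rate 1.

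To check feasibility, fix $t$ and $d$, and let $I_\ell$ be the window of level $\ell$ that contains $t$. Let $\alpha_\ell$ be the sum of $\varphi_k(\xi_{d,I_\ell})$ over the running jobs $(I_\ell,k)$. Let $\psi_\ell$ be the $\psi$-factor of $I_\ell$ for the half that contains $t$.

Each row of the table gives $\alpha_\ell+\psi_\ell\le1$, in both halves. By induction on the number of levels, the load
$$\sum_\ell\alpha_\ell\prod_{\ell'>\ell}\psi_{\ell'}$$
is at most 1. Every job finishes within its window. Hence, for all symbols and secrets, there is a schedule of speed 1 and cost at most
$$KLN=K^3N.\tag{16}$$

**3) Choice of the resources:** Draw all symbols independently, with probability $1/3$ for $\diamond$, $1/3$ for $*$, and $1/(3K)$ for each $k\in[K]$. Regard the secrets as fixed for now.

For $t\in I$, define a function $\lambda_{I,t}$ on symbols as follows.

- Always $\lambda_{I,t}(\diamond)=3(1-1/K)$.
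- If $t$ is in the first half of $I$, then $\lambda_{I,t}(*)=3/K$.
- If $t$ is in the second half of $I$, then $\lambda_{I,t}(\kappa_I)=3$.
- All other values are zero.

This function has mean 1. Therefore
$$\omega_d(t)=\prod_{I\ni t}\lambda_{I,t}(\xi_{d,I})$$
has mean 1 and lies in $[0,3^L]$.

For $j=(I,k)$ and $t\in[r_I,E_I)$, let $\mu_j(t)=\mathbb E[\omega_d(t)\,b_{j,d}]$. For other $t$, put $\mu_j(t)=0$. The expectation factorizes over windows.

A time $t\in[r_I,E_I)$ lies in the same half of each ancestor as $I$ does. An ancestor contributes
$$(1-1/K)+\tfrac1K(1-1/K)=1-1/L$$
in its first half, and $(1-1/K)+1/K=1$ in its second half. Together the ancestors contribute at least $(1-1/L)^{L-1}\ge1/e$. The window $I$ itself contributes
$$\begin{cases}1/K^2&\text{if $t$ is in the first half of }I,\\ \mathbb I[k=\kappa_I]/K&\text{if $t$ is in the second half of }I,\\ 2/(3K)&\text{if $t$ is after }I.\end{cases}\tag{17}$$
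All remaining windows contribute 1. In particular, every nonzero $\mu_j(t)$ is at least $1/(eK^2)$.

We claim that the symbols can be fixed so that, for all secrets, all $t\in[0,N)$ and all jobs $j$,
$$\frac1D\sum_d\omega_d(t)\le2,\qquad\frac1D\sum_d\omega_d(t)\,b_{j,d}\ge\frac{\mu_j(t)}2.\tag{18}$$
To count the nontrivial conditions, note that $t$ matters only through one of $2N$ intervals of length $1/2$. Only the secrets of the $L$ windows containing $t$ matter. At most $LMK$ jobs have $\mu_j(t)>0$. The number of conditions is thus at most
$$2N\cdot K^L(1+LMK)\le(2MK)^{2L}.$$

By Lemma 2.1, each condition fails with probability at most $\exp(-D/(8eK^23^L))$. We have $D\ge4^L\ln(2MK)$, and $(4/3)^L>16eK^4$ because $K\ge131$. So this probability is less than $(2MK)^{-2L}$, and a union bound proves the claim.

Fix such symbols. By (18), every column is nonzero. Now let $q(t)$ be any rate vector that is feasible at speed $\sigma$. Multiply the constraint of resource $d$ by $\omega_d(t)/D$, sum over $d$, and apply (18). This gives
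$$\sum_j\mu_j(t)\,q_j(t)\le4\sigma\qquad\text{for all }t\in[0,N).\tag{19}$$

**4) Online cost:** Choose the secrets independently and uniformly, and fix the random bits of the algorithm. Expectations now refer to the secrets. Let $Y_I$ be the work done on $(I,\kappa_I)$ during $[r_I,E_I)$. Write $Y_I=Y_I'+Y_I''$, where $Y_I'$ is the part done in the first half of $I$.

Before the midpoint of $I$, the behavior of the algorithm is independent of $\kappa_I$. The expected total work on all $K$ jobs of $I$ in its first half is therefore $K\,\mathbb E[Y_I']$. By (17),
$$\mathbb E\int\sum_k\mu_{(I,k)}(t)\,q_{(I,k)}(t)\,dt\ \ge\ \frac{K\,\mathbb E[Y_I']}{eK^2}+\frac{2\,\mathbb E[Y_I'']}{3eK}\ \ge\ \frac{2\,\mathbb E[Y_I]}{3eK}.$$
Summing over windows and integrating (19) over $[0,N)$ gives
$$\sum_I\mathbb E[Y_I]\le6eK\sigma N.$$

By Markov's inequality, job $(I,\kappa_I)$ finishes by $E_I$ with probability at most $2\,\mathbb E[Y_I]/|I|$. Otherwise its flow time is at least $E_I-r_I$. Using (15) and $K\ge48e\sigma$,
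$$\mathbb E[J]\ge\sum_I(E_I-r_I)\Big(1-\frac{2\,\mathbb E[Y_I]}{|I|}\Big)\ge\frac{K^2MN}2-12eK\sigma MN\ge\frac{K^2MN}4.$$

This bound survives averaging over the random bits of the algorithm. So for some fixed choice of secrets, the expected cost of the algorithm is at least $K^2MN/4$. Comparison with (16) gives the ratio $M/(4K)$. ∎

## 6. Numerical Example

The following example, which can be computed by hand, shows how the quote limits reservations. Let $D=1$ and $\varepsilon=1$, so that $\gamma\approx1.048$ and $\Lambda\approx209.6$. Release many jobs of unit size and unit weight at time 0, each able to use the whole resource.

Suppose that all jobs before $j$ have received the smallest horizon $\Lambda$. Their clocks run no faster than $\tau_j$, so all of them are open when $\tau_j=\Lambda$. Equations (3) and (5) then give $Q_1(\Lambda)=0$ and, as long as job $j$ also receives the horizon $\Lambda$,
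$$Q_{j+1}(\Lambda)=1.01\,Q_j(\Lambda)+1/\Lambda.$$
Hence $Q_j(\Lambda)=(100/\Lambda)(1.01^{j-1}-1)$.

The test (4) reads $Q_j(\Lambda)\le100$. The first 538 jobs pass it, and job 539 must take a longer horizon. The reserved load of the first 538 jobs is at most $538/\Lambda\approx2.6$, compared with the bound $2m/\gamma\approx13.4$ of Theorem 4.2. We have made no attempt to optimize the constants.

## 7. Future Directions

For jobs of known size, speed $\Theta(\sqrt{\log D})$ is necessary and sufficient for a constant competitive ratio on $D$ resources. Three questions remain.

First, the policy uses job sizes to choose horizons. The lower bound also applies when sizes are unknown, but we do not know whether speed $O(\sqrt{\log D})$ suffices in that case.

Second, the lower bound uses general nonnegative columns, so particular systems such as network routing may need less speed.

Third, Corollary 4.5 shows that the ratio drops from $e^{\Omega(\sqrt D)}$ to a constant within a constant factor of speed. It would be interesting to know whether this drop occurs at a sharp threshold.
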